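\documentclass[11pt, letterpaper]{article}
\title{The Soundness Threshold of the Plane versus Plane Test}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{fullpage,amsthm,amsmath,amssymb,times,hyperref}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\edit}{edit}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
In the plane versus plane test of Raz and Safra, a table assigns a polynomial of degree at most $d$ to each affine plane in $\Ff_q^n$, and the tester checks that two random planes through a random line agree on that line. The soundness threshold is the smallest acceptance probability $\eps$ that forces an $\Omega(\eps)$ fraction of the table to come from one global polynomial. It was known to lie between $\Omega(1/q)$ and $O(d/q)$.

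We prove that the threshold is $O(1/q+d/q^{3/2})$ over every finite field, in every dimension, and for all degrees up to a small constant times $q$. We also prove that the second term is necessary when $q$ is a power of $4$, so the bound is tight. In particular, the threshold is $\Theta(1/q)$ for all $d\leq\sqrt q$, with no dependence on the degree, and it is $O(1/\sqrt q)$ even when $d$ is proportional to $q$.
\end{abstract}

\section{Introduction}
\subsection{Low degree testing}
Low degree tests verify, with very few queries, that a table encodes a polynomial $g\colon\Ff_q^n\to\Ff_q$ of total degree at most $d$. They are at the core of algebraic constructions of PCPs~\cite{RSu,ALMSS}, where their soundness limits the soundness of the resulting proof system. We study the test that Raz and Safra~\cite{RS} introduced in order to construct PCPs with sub-constant error. A \emph{planes table} $T$ assigns to each affine plane $P\subseteq\Ff_q^n$ a polynomial $T(P)$ on $P$ of degree at most $d$. The plane versus plane test is the following:
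\begin{enumerate}
\item Sample a uniformly random affine line $\ell\subseteq\Ff_q^n$.
\item Sample two planes $P,P'\supseteq\ell$, uniformly and independently.
\item Accept if $T(P)|_\ell=T(P')|_\ell$.
\end{enumerate}
The \emph{soundness threshold} of the test is the smallest $\eps$ such that whenever $T$ passes with probability $\eps$, some polynomial $g$ of degree at most $d$ satisfies $g|_P=T(P)$ for an $\Omega(\eps)$ fraction of the planes.

Raz and Safra bounded the threshold by $\mathrm{poly}(n,d)/q^{\Omega(1)}$, and Moshkovitz and Raz~\cite{MR} improved the exponent of $q$ to $1/8$. Progress then came from replacing planes by $3$-dimensional subspaces. For these cube tests, Bhangale, Dinur and Livni Navon~\cite{BDN} obtained $\mathrm{poly}(d)/\sqrt q$, and Minzer and Zheng~\cite{MZ} obtained $O(d^6/q)$. The latter paper describes planes tables that pass with probability $\Omega(1/q)$ and have no global structure, and it asks for the threshold of the plane versus plane test. The best previous bound is $O(d/q)$, due to Bhangale and Richelson~\cite{BR}. For the related line versus point test, see~\cite{AS,HKSS} and the recent tight bound of~\cite{DKTZ}.

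This leaves a gap of a factor $d$. The gap is polynomial in $q$ when $d=q^{\Omega(1)}$, and for $d=\Omega(q)$ the known bound is only a constant. The value $d/q$ is a natural barrier: it is the probability with which two different polynomials may agree at a point, and below it such coincidences can be more common than acceptance. We show that the threshold is nevertheless much smaller, and that neither of the two known bounds is the answer in general.

\begin{theorem}\label{th:main}
There is an absolute constant $c>0$ such that for every $\delta>0$ there is $K>0$ for which the following holds. Let $q$ be a prime power, $n\geq3$ and $1\leq d\leq cq$. Suppose that a planes table $T$ passes the test with probability
\[
\eps\geq K\left(\frac1q+\frac{d}{q^{3/2}}\right).
\]
Then there is a polynomial $g$ of degree at most $d$ such that $g|_P=T(P)$ for at least a $(1-\delta)\eps$ fraction of the planes $P$.
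\end{theorem}

\begin{theorem}\label{th:lower}
Let $q$ be a sufficiently large even power of a prime $p$, let $n\geq3$ and let $1\leq d<q$. There is a planes table that passes the test with probability at least $d/(2p\,q^{3/2})$, such that every polynomial agrees with it on at most a $5/q$ fraction of the planes.
\end{theorem}

Together with the example in~\cite{MZ}, these theorems show that for $q$ a power of $4$ the threshold is
\[
\Theta\left(\frac1q+\frac d{q^{3/2}}\right),
\]
so its behavior changes at $d=\sqrt q$. Over every field, the threshold is $\Theta(1/q)$ for all $d\leq\sqrt q$. Our lower bound uses a subfield, and we do not know whether the term $d/q^{3/2}$ is needed over prime fields.

\subsection{Proof Overview}
\paragraph{High level description.}
The heart of the proof is the case $n=3$. Call two planes adjacent if they agree on their common line. Like Raz and Safra, we show that adjacency is nearly transitive. Their argument uses the fact that two non-adjacent planes agree on at most $d$ points, which says nothing when $\eps\ll d/q$.

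We instead fix a point $x$ and study the planes through it. These correspond to lines in a $2$-dimensional space, and the Taylor expansion of $T(P)$ at $x$ gives a curve above each line. Adjacent planes give intersecting curves, and because there are many intersections, the curves lie on a surface of low degree. The key fact is that an \emph{irreducible} surface of degree well below $\sqrt q$ has few rational points, by Weil's bound. The curves on it therefore have too little room to avoid each other, and almost every two of them meet. Thus the planes through $x$ split into near-cliques. Weil's bound is the source of the exponent $3/2$.

\paragraph{A more detailed description.}
We cannot use the whole Taylor expansion at once, as the surface would have too large a degree. We use it up to order $j$, for $j=1,2,4,\ldots$, and refine a partition of the planes at each step. For a part with $L$ planes in which each plane has $\tau$ neighbors, the surface has degree about $jL/\tau$. Now most pairs in the part agree to order $j$ at $x$, while the orders of agreement of a non-adjacent pair sum to at most $d$ over all points. On average this gives $jL\lesssim dq$, and since $\tau\approx\eps q^2$, the degree is about $d/(\eps q)$ at every step. This is below $\sqrt q$ exactly when $\eps\gg d/q^{3/2}$. The same count pays for the edges lost in all the steps together, so no logarithmic factor appears. This is done in Sections~\ref{sec:points}--\ref{sec:local}.

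In Section~\ref{sec:cube} we deduce near transitivity in dimension $3$ and attach a polynomial to each near-clique. In Section~\ref{sec:proof} we pass to general $n$. As in~\cite{STV,BDN,MZ}, we fix a piece of advice and define a function by a plurality vote. Our advice is a line and a polynomial on it, rather than a point and a value. This lowers the probability of a coincidence from $d/q$ to $d/q^2$.

Interpolating a surface through a table, and controlling its factors by a power series root, come from the analyses of line tests in~\cite{AS,HKSS} and from effective irreducibility theorems~\cite{Kal}. Bhangale and Richelson~\cite{BR} brought algebraic methods from line tests to the plane versus plane test. Interpolating through a random sample of lines is the degree reduction method of Guth and Katz~\cite{GK}. The lower bound uses subspace polynomials, whose use against list decoding goes back to~\cite{BKR}.

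\section{Preliminaries}
\subsection{Notations}
We prove Theorem~\ref{th:main} in projective space. Let $V=\Ff_q^{n+1}$. From now on, \emph{points, lines, planes} and \emph{cubes} are linear subspaces of $V$ of dimensions $1,2,3$ and $4$, unless they are called affine. A \emph{form} is a homogeneous polynomial of degree $d$, possibly zero. A table assigns a form $T(P)$ to each plane $P$, and the test is defined as before.

This is no loss of generality. Given an affine table, homogenize each entry and assign $0$ to the planes at infinity. At most a $q^{-2}$ fraction of the lines and a $q^{-3}$ fraction of the planes lie at infinity, and on the other lines the two tests coincide. The resulting changes are absorbed by adjusting $\delta$.

Two distinct planes are \emph{adjacent} if they meet in a line and their forms agree on it. Whenever we count pairs, we count ordered pairs of distinct elements. We write
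\[
\theta=\frac1q+\frac d{q^{3/2}}.
\]
The notation $O(\cdot)$ hides absolute constants. We assume $d\leq cq$, where $c\leq10^{-3}$ is small enough for Theorem~\ref{th:FS} below to apply.

\subsection{Grassmann Graphs and Near Transitivity}
\begin{lemma}\label{lm:sample}
Let $f$ be a real function on the points of a projective space over $\Ff_q$, and let $f(\ell)$ be its average on a line $\ell$. Then $\E_\ell[(f(\ell)-\E f)^2]\leq\E[f^2]/q$.
\end{lemma}
\begin{proof}
Two distinct random points of a random line form a uniformly random pair of distinct points. The values of $f$ at such a pair are not positively correlated, and a line has $q+1$ points.
\end{proof}
We apply this lemma to three projective spaces: the planes in a cube, the lines in a plane (both by duality), and the planes containing a fixed line. We also use the eigenvalue bound for the Grassmann graph; see~\cite[Lemma~2.1]{MZ}.

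\begin{lemma}\label{lm:expansion}
If $S$ is a set of planes of measure $\mu$, then two random distinct planes meeting in a line both lie in $S$ with probability at most $\mu^2+\mu/q$.
\end{lemma}

For a graph $G$, let $\edit(G)$ be the minimum, over partitions of the vertices, of the number of adjacent pairs in different parts plus the number of non-adjacent pairs in the same part. Let $\Delta(v)$ be the degree of a vertex $v$, let $b(v)$ be the number of non-adjacent pairs among its neighbors, and set
\[
I(G)=\sum_{v:\,\Delta(v)>0}\frac{b(v)}{\Delta(v)}.
\]

\begin{lemma}\label{lm:edit}
$I(G)\leq3\edit(G)$.
\end{lemma}
\begin{proof}
Fix an optimal partition. For $v$ in a part $S$, let $o_v$ be the number of neighbors of $v$ outside $S$ and $m_v$ the number of other vertices of $S$ not adjacent to $v$. If $\Delta(v)\geq|S|/2$, then $b(v)/\Delta(v)\leq2o_v+\frac2{|S|}\sum_{w\in S}m_w$. Otherwise $b(v)/\Delta(v)\leq\Delta(v)\leq m_v$. Sum over $v$.
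\end{proof}

\subsection{Algebraic Facts}
We use the following standard results.
\begin{itemize}
\item \emph{B\'ezout's bound}; see~\cite{CM}. Two coprime polynomials in $\Ff_q[u_1,u_2,z]$ of degrees at most $s$ and $s'$ vanish together on at most $ss'$ irreducible curves, and on at most $ss'q$ points of $\Ff_q^3$.
\item \emph{Weil's bound and Riemann's inequality}~\cite{Sti}. An absolutely irreducible curve $R(t,z)=0$ over $\Ff_q$ has at most $q+1+2\deg_tR\cdot\deg_zR\cdot\sqrt q$ smooth rational points.
\item A polynomial that is irreducible over $\Ff_q$ and has a smooth rational zero is absolutely irreducible.
\end{itemize}
We also need the line test in the high agreement regime.

\begin{theorem}[\cite{FS}; see also \cite{HKSS}]\label{th:FS}
There is an absolute constant $K_0$ such that the following holds for $q>K_0d$. Let $f\colon\Ff_q^m\to\Ff_q$, and let each affine line $\ell$ be assigned a polynomial $h_\ell$ of degree at most $d$. If $\Pr_{\ell,\,v\in\ell}[f(v)\neq h_\ell(v)]\leq\gamma<0.01$, then $f$ differs from some polynomial of degree at most $d$ on at most a $4\gamma$ fraction of $\Ff_q^m$.
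\end{theorem}

In the next lemma, $f$ is a function on $V$ with $f(\lambda v)=\lambda^df(v)$ for all scalars $\lambda$, so that agreement with a form at a point is well defined.

\begin{lemma}\label{lm:glue}
Let $1/q\leq\beta\leq10^{-3}$. Let $(W,h)$ be a random pair consisting of a subspace $W\subseteq V$ of dimension at least $2$ and a form $h$ on $W$. Suppose that
\begin{enumerate}
\item a random line in $W$ is within total variation distance $\beta$ of a uniform line in $V$, and
\item for some $f$ as above, $\Pr[h(x)\neq f(x)]\leq\beta$, where $x$ is a random point of $W$.
\end{enumerate}
Then there is a form $g$ on $V$ with $\Pr[g|_W\neq h]\leq45\beta$.
\end{lemma}
\begin{proof}
On each line take the form closest to $f$. Its distance from $f$ is at most $2\beta$ on average over a uniform line. Except with probability $1/q$, a random affine line of $V$ misses the origin. It then spans a uniform line, and a random vector on it is a uniform nonzero vector of that line. So Theorem~\ref{th:FS} applies with $\gamma=3\beta$, and gives a polynomial $g$ within distance $12\beta$ of $f$.

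A random nonzero $v\in W$ is within distance $2\beta$ of uniform on $V$, so $\Pr[g(v)\neq h(v)]\leq15\beta$. If $g|_W\neq h$, then by the Schwartz--Zippel lemma they differ on at least a third of the nonzero vectors of $W$. Hence $\Pr[g|_W\neq h]\leq45\beta$. Finally, replace $g$ by its homogeneous part of degree $d$.
\end{proof}

\section{The Main Argument}
\subsection{Irreducible surfaces have few points}\label{sec:points}
For an integer $j\geq1$, the \emph{$j$-degree} of $A(u_1,u_2,z)$ is its degree when $u_1,u_2$ have weight $1$ and $z$ has weight $j$. It is at least the total degree, and it is additive under products. The next lemma is an estimate of Lang--Weil type that holds for degrees up to a constant times $\sqrt q$.

\begin{lemma}\label{lm:points}
For every $\eta>0$ there is $K$ such that the following holds. Let $A\in\Ff_q[u_1,u_2,z]$ be irreducible, with $\deg_zA\geq1$ and $j$-degree $s\leq\sqrt q/K$. Then $A$ has at most $(1+\eta s/j)q^2$ zeros in $\Ff_q^3$.
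\end{lemma}
\begin{proof}
Suppose that $\partial_zA=0$. Then $A=\tilde A(u,z^p)$, where $p$ is the characteristic. The polynomial $\tilde A$ is irreducible, has $pj$-degree $s$, and has as many zeros as $A$. By induction on $\deg_z A$ we may therefore assume $\partial_zA\neq0$. Let $\mu=\deg_zA\leq s/j$. Call a zero of $A$ \emph{regular} if $\partial_zA$ does not vanish there. By B\'ezout's bound, at most $s^2q\leq q^2/K^2$ zeros are not regular.

Fix a large integer $k$, depending on $\eta$. For an affine line $m\subseteq\Ff_q^2$, let $A_m(t,z)$ be the restriction of $A$ to $m\times\Ff_q$. A regular zero above $m$ lies on exactly one irreducible factor of $A_m$. This factor is absolutely irreducible, involves $z$, and is smooth at that zero. Call such a factor \emph{small} if its $j$-degree is at most $kj$ and its degree in $z$ is less than $\mu$.

At most $s/(kj)+1$ factors of $A_m$ are not small. A factor of $j$-degree $s'$ satisfies $\deg_t\cdot\deg_z\leq s'^2/j$, and the values $s'$ sum to at most $s$. By Weil's bound, the number of regular zeros on factors that are not small is at most
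\begin{equation}\label{eq:weil}
\Big(\frac s{kj}+1\Big)(q+1)+\frac{2s^2}j\sqrt q\ \leq\ q+1+\frac sj\Big(\frac2k+\frac2K\Big)q.
\end{equation}

We claim that a fixed regular zero lies on a small factor for at most $O(k^3s^2)$ lines $m$. Translate so that the zero lies above the origin, and let $\Phi\in\Ff_q[[u_1,u_2]]$ be the power series root of $A$ through it. Let $\lambda$ be an indeterminate and $N=2ks+1$. Consider the linear system
\begin{equation}\label{eq:system}
R\big(t,\Phi(t,\lambda t)\big)\equiv0\pmod{t^N}
\end{equation}
in the coefficients of a polynomial $R(t,z)$ with $\deg_tR\leq kj$ and $\deg_zR\leq\min(k,\mu-1)$. It has at most $(k+1)(kj+1)$ unknowns, and its entries are polynomials in $\lambda$ of degree less than $N$.

This system has no nonzero solution over $\Ff_q(\lambda)$. Indeed, $A(t,\lambda t,z)$ is irreducible over the field $\Ff_q(\lambda,t)=\Ff_q(u_1,u_2)$, and $\deg_zR<\mu$. So the resultant of $A(t,\lambda t,z)$ and $R$ with respect to $z$ would be a nonzero polynomial in $t$, of degree at most $ks+\mu kj<N$. It lies in the ideal that they generate, so substituting $z=\Phi(t,\lambda t)$ shows that it is divisible by $t^N$, a contradiction.

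Thus some maximal minor of the system is a nonzero polynomial in $\lambda$, of degree at most $(k+1)(kj+1)N=O(k^3s^2)$. If the zero lies on a small factor above the line of slope $\lambda_0$, then this factor solves~\eqref{eq:system} at $\lambda=\lambda_0$, so $\lambda_0$ is a root of the minor. Only the vertical line has no slope, and the claim follows.

There are $q(q+1)$ affine lines, and $q+1$ pass through each point. Summing~\eqref{eq:weil} over all of them shows that the number $N_0$ of regular zeros satisfies
\[
N_0\Big(1-O\big(k^3/K^2\big)\Big)\leq q\Big(q+1+\frac sj\Big(\frac2k+\frac2K\Big)q\Big).
\]
Since $s/j\geq1$ and $q\geq K^2$, the lemma follows by taking first $k$ and then $K$ large enough.
\end{proof}

\subsection{Curves on an irreducible surface form a near-clique}
In this section $\Ll$ is a set of $L$ distinct affine lines in $\Ff_q^2$, and each $\ell\in\Ll$ carries a polynomial $\varphi_\ell$ of degree at most $j$. Two lines \emph{agree} if they meet at a point where their polynomials take the same value. A polynomial $A$ \emph{vanishes on $\ell$} if $A(u,\varphi_\ell(u))$ is the zero polynomial on $\ell$.

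Call a point of $\Ff_q^2$ \emph{heavy} if it lies on more than $2L/q$ lines of $\Ll$.

\begin{lemma}\label{lm:heavy}
At most $4qL$ pairs of lines meet at a heavy point.
\end{lemma}
\begin{proof}
Let $m_u$ be the number of lines through $u$. Then $\sum_um_u=qL$ and $\sum_um_u^2\leq qL+L^2$, so $\sum_u(m_u-L/q)^2\leq qL$. At a heavy point, $m_u\leq2(m_u-L/q)$.
\end{proof}

\begin{lemma}\label{lm:interpolate}
Let $H$ be a graph on $\Ll$ whose edges join agreeing lines. Suppose that each line has at least $\tau$ neighbors, of which at most $M$ pass through any one point. If $D$ is an integer with
\[
\frac{300jL}\tau\leq D\leq\frac\tau{8M},
\]
then some nonzero polynomial of $j$-degree at most $D$ vanishes on all but $3\exp(-D)L$ lines.
\end{lemma}
\begin{proof}
Sample each line independently with probability $\pi=8D/\tau\leq1/M$. Fix $\ell\in\Ll$. If $c_u$ neighbors of $\ell$ pass through $u\in\ell$, then one of them is sampled with probability at least $\pi c_u/2$, and these events are independent for different $u$. So the expected number of points of $\ell$ on a sampled neighbor is at least $4D$. By the Chernoff bound, there are more than $D$ such points except with probability $\exp(-D)$. By Markov's inequality we may fix a sample of at most $3\pi L$ lines for which all but $3\exp(-D)L$ lines have more than $D$ such points.

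Vanishing on the sample imposes at most $3\pi L(D+1)\leq48D^2L/\tau$ linear conditions. There are at least $D^3/(6j)$ monomials of $j$-degree at most $D$, which is more, so a nonzero solution $A$ exists. On a line $\ell$ with more than $D$ such points, $A(u,\varphi_\ell(u))$ has degree at most $D$ and more than $D$ roots.
\end{proof}

\begin{lemma}\label{lm:clique}
For every $\delta>0$ there is $K$ such that the following holds. Suppose that an irreducible polynomial $A$ of $j$-degree $s\leq\sqrt q/K$ vanishes on all lines of $\Ll$, and that the number $E$ of agreeing pairs is at least $KqL$. Then $E\geq(1-\delta)L^2$.
\end{lemma}
\begin{proof}
Let $Z=L^2/E\geq1$. Since $L\geq Kq>s$, the polynomial $A$ involves $z$. The graph of each $\varphi_\ell$ consists of $q$ zeros of $A$. By Cauchy--Schwarz, the union of these graphs has at least $(qL)^2/(E+qL)$ points. So Lemma~\ref{lm:points}, with a small $\eta\leq1$, gives
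\begin{equation}\label{eq:Z}
Z\leq(1+1/K)(1+\eta s/j).
\end{equation}
In particular $Z\leq4s/j$. We show that conversely $s=O(jZ)$.

Remove the agreeing pairs that meet at heavy points; at least $E/2$ pairs remain. Then repeatedly remove lines of degree less than $\tau=E/(4L)$. This removes fewer than $E/2$ pairs, so it leaves a nonempty graph of minimum degree at least $\tau$. Let $M=2L/q$ and $D=\lceil1200jZ\rceil\leq5000s$. For large $K$ we have $\tau/(8M)=q/(64Z)\geq q/(256s)\geq D$. By Lemma~\ref{lm:interpolate}, a nonzero polynomial $B$ of $j$-degree at most $D$ vanishes on at least $\tau/2\geq Kq/8>sD$ lines. By B\'ezout's bound, $A$ divides $B$.

Hence $s\leq D\leq1201jZ$, and~\eqref{eq:Z} becomes $Z\leq(1+1/K)(1+1201\eta Z)$. For $\eta$ small and $K$ large, this gives $Z\leq1+\delta$.
\end{proof}

\subsection{The planes through a point}\label{sec:local}
In this section and the next we fix a cube and consider only the planes in it. Any two of them meet in a line. Let $G$ be their adjacency graph, and let $G_x$ be the subgraph induced on the $q^2+q+1$ planes through a point $x$.

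For distinct planes $P,P'\ni x$, let $a_x(P,P')$ be the order to which the binary form $(T(P)-T(P'))|_{P\cap P'}$ vanishes at $x$. It is infinite exactly when the planes are adjacent. Let $E_x$ be the number of adjacent pairs in $G_x$, and let $B_x$ be the sum of $a_x$ over the non-adjacent pairs.

\begin{lemma}\label{lm:local}
For every $\delta>0$ there is $K$ such that
\[
\edit(G_x)\leq\delta E_x+K\Big(q^3+\frac{B_x}{\sqrt q}\Big).
\]
\end{lemma}
\begin{proof}
We may assume that $\delta\leq1/2$ and that $q$ is large in terms of $\delta$. It suffices to prove the bound with $O(\delta)$ in place of $\delta$.

\paragraph{Setup.}
Identify $x$ with a vector spanning it, and choose a complement $U$ of $x$ in the cube. For $u\in P\cap U$, write
\[
T(P)(x+u)=\sum_{i=0}^dT_i^P(u),
\]
where $T^P_i$ is homogeneous of degree $i$; set $T_i^P=0$ for $i>d$. Fix an affine plane $\Pi\subseteq U$ that misses the origin, and identify it with $\Ff_q^2$. All but one of the planes through $x$ meet $\Pi$ in an affine line, and these lines are distinct. We ignore the exceptional plane, which costs $O(q^2)$ pairs, and identify the others with their lines. If the lines of $P$ and $P'$ meet at $u$, then $a_x(P,P')$ is the least $i$ with $T_i^P(u)\neq T^{P'}_i(u)$.

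Partition the planes according to the value $T(P)(x)$. No edge joins different classes. Fix a class $S_0$ of size $L_0$, and let $E_0$ and $B_0$ be the contributions of its pairs to $E_x$ and $B_x$. Let $K_1$ be the constant of Lemma~\ref{lm:clique} for $\delta/2$, and put $K_2=1000K_1$ and $\kappa=K_2/\sqrt q$. We show that the graph induced on $S_0$ has edit distance
\begin{equation}\label{eq:goal}
O\Big(\delta E_0+K_2qL_0+\frac\kappa\delta B_0\Big).
\end{equation}
Summing over the classes then proves the lemma. The bound is trivial if $L_0\leq q$, so assume $L_0>q$.

Discard the adjacent pairs whose lines are parallel or meet at a point that is heavy for $S_0$. By Lemma~\ref{lm:heavy} this costs $O(qL_0)$ pairs. In the remaining graph $H$, a line has at most $M=2L_0/q$ neighbors through any point.

Call a set $S\subseteq S_0$ \emph{$j$-coherent} if at least $(1-\delta)|S|^2$ of its pairs have $a_x\geq j$. Let $J$ be the power of $2$ with $\delta/(2\kappa)<J\leq\delta/\kappa$. For $j=1,2,4,\ldots,J$ we construct a family $\Ss_j$ of disjoint $j$-coherent sets, starting from $\Ss_1=\{S_0\}$. Along the way we discard pairs, so that every remaining edge of $H$ lies inside a member of $\Ss_j$.

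\paragraph{One refinement step.}
Let $S\in\Ss_j$ with $j<J$, let $L=|S|$, and set
\[
\tau=K_2q+\kappa L_0+\kappa jL,\qquad D=\Big\lceil\frac{600jL}\tau+3\ln q\Big\rceil.
\]
Then $D\leq600/\kappa+3\ln q+1\leq\sqrt q/K_1$. Also $\tau/M\geq\kappa q/2=K_2\sqrt q/2$. It follows that $D\leq\tau/(8M)$ and $M/\tau\leq\kappa$. We refine $S$ as follows.

\begin{enumerate}
\item Repeatedly delete a line with fewer than $\tau$ neighbors in $H$ among the remaining lines of $S$. This costs at most $2(K_2q+\kappa L_0)$ pairs per deleted line, plus $2\kappa jL^2$ pairs in total.

\item For random $c_0,\ldots,c_{2j-1}\in\Ff_q$, give the line of $P$ the polynomial $\varphi_P=\sum_{i<2j}c_iT_i^P$, which has degree at most $2j$. All edges of $H$ join agreeing lines. Call a pair \emph{false} if its lines agree although $a_x<2j$. A pair is false with probability at most $1/q$, so we may fix the $c_i$ so that $S$ has at most $L^2/q$ false pairs.

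\item Apply Lemma~\ref{lm:interpolate} to the remaining lines, with $2j$ in place of $j$. Since $3\exp(-D)L<1$, we get a nonzero polynomial of $2j$-degree at most $D$ that vanishes on all of them. Let $A_1,A_2,\ldots$ be its irreducible factors. Put each line in the group of the first factor that vanishes on it, and discard the edges between different groups.

If $\ell$ is in group $i$, then its neighbors in earlier groups meet it at roots of $\prod_{i'<i}A_{i'}(u,\varphi_\ell(u))$. This is a nonzero polynomial on $\ell$ of degree at most $D$. So the cost is at most
\[
2DML\leq1200\kappa jL^2+8ML\ln q.
\]

\item Delete every group $S'$ that contains fewer than $K_2q|S'|$ pairs of $H$. This costs at most $K_2q$ pairs per deleted line. Also delete every group $S'$ with more than $\delta|S'|^2/2$ false pairs. The squares of the sizes of these groups sum to at most $2L^2/(\delta q)\leq\kappa L^2$, which bounds the cost.
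\end{enumerate}
By Lemma~\ref{lm:clique}, a surviving group $S'$ has at least $(1-\delta/2)|S'|^2$ agreeing pairs. At most $\delta|S'|^2/2$ of them are false, so $S'$ is $2j$-coherent. The surviving groups, over all $S\in\Ss_j$, form $\Ss_{2j}$.

\paragraph{The total cost.}
A line is deleted at most once, so the costs charged to deleted lines sum to $O(K_2qL_0+\kappa L_0^2)$. There are at most $\log_2q$ steps, so the terms $8ML\ln q$ sum to $O(L_0^2\log^2q/q)=O(\kappa L_0^2)$. Every pair in $S_0$ has $a_x\geq1$, so $L_0^2\leq L_0+B_0+E_0$.

The other costs sum to $O(\kappa)\sum_j\sum_{S\in\Ss_j}j|S|^2$. By coherence, $|S|^2$ is at most twice the number of pairs in $S$ with $a_x\geq j$. As $j$ runs over powers of $2$, each pair of $S_0$ contributes at most $4\min(a_x,J)$ to the double sum. The double sum is therefore at most $4(B_0+JE_0)$. Since $\kappa J\leq\delta$, the number of discarded pairs is within~\eqref{eq:goal}.

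Now partition $S_0$ into the members of $\Ss_J$ and singletons. Every adjacent pair in different parts has been discarded. At most $B_0/J$ non-adjacent pairs have $a_x\geq J$. By coherence, $\sum_{S\in\Ss_J}|S|^2\leq2(E_0+B_0/J)$, and the number of non-adjacent pairs inside the parts is at most
\[
\delta\sum_{S\in\Ss_J}|S|^2+\frac{B_0}J=O\Big(\delta E_0+\frac\kappa\delta B_0\Big).
\]
This proves~\eqref{eq:goal}.
\end{proof}

\subsection{Local agreement inside a cube}\label{sec:cube}
The cube contains $N=q^3+q^2+q+1$ planes and the same number of points. Let $E$ be the number of adjacent pairs in $G$.

\begin{lemma}\label{lm:transitive}
For every $\delta>0$ there is $K$ such that $I(G)\leq\delta E+K\theta q^6$.
\end{lemma}
\begin{proof}
Fix a plane $P$ of degree $\Delta>0$. For a line $\ell\subseteq P$, let $c_\ell\leq q$ be the number of neighbors of $P$ that contain $\ell$. For $x\in P$, the degree of $P$ in $G_x$ is $\Delta_x=\sum_{\ell\ni x}c_\ell$, and the mean of $\Delta_x$ over $x \in P$ is some $m\leq\Delta/q$. By Lemma~\ref{lm:sample},
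\[
\sum_{x\in P}(\Delta_x-m)^2=O\Big(q\sum_\ell c_\ell^2\Big)=O(q^2\Delta).
\]
Any two neighbors of $P$ share a point of $P$. Hence $b(P)\leq\sum_{x\in P}b_x(P)$, where $b_x$ is computed in $G_x$. If $0<\Delta_x\leq2m$, then $b_x(P)/\Delta\leq\frac2q\cdot b_x(P)/\Delta_x$. If $\Delta_x>2m$, then $b_x(P)\leq4(\Delta_x-m)^2$. Summing over $P$ gives
\[
I(G)\leq\frac2q\sum_xI(G_x)+O(q^5).
\]
We have $\sum_xE_x=(q+1)E$. A nonzero binary form has at most $d$ roots counted with multiplicity, so $\sum_xB_x\leq dN^2$. By Lemmas~\ref{lm:edit} and~\ref{lm:local},
\[
I(G)\leq O(\delta E)+O\Big(\frac Kq\Big(q^3N+\frac{dN^2}{\sqrt q}\Big)\Big)=O(\delta E+K\theta q^6).
\]
Rescaling $\delta$ completes the proof.
\end{proof}

\begin{lemma}\label{lm:dense}
There are absolute constants $K_3\geq 2$ and $\beta_0>0$ such that the following holds. Let $\Nn$ be a set of at least $K_3q^2$ planes in the cube with at most $\beta_0|\Nn|^2$ non-adjacent pairs. Then some form $g$ satisfies $g|_P=T(P)$ for at least $0.9|\Nn|$ planes $P\in\Nn$.
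\end{lemma}
\begin{proof}
We apply Lemma~\ref{lm:glue} in the cube, with $\beta=10^{-3}$, to the pair $(P,T(P))$ for a uniform $P\in\Nn$. Let $\mu=|\Nn|/N$. By Lemma~\ref{lm:sample}, a random line of $P$ is within distance $1/\sqrt{q\mu}\leq\sqrt{2/K_3}\leq\beta/2$ of uniform. The same is then true for a random point $x$ of $P$.

Let $f(x)$ be the most common value at $x$ among the planes of $\Nn$ through $x$. Choose $P'\in\Nn$ through $x$ uniformly. Then $\Pr[T(P)(x)\neq f(x)]$ is at most the probability that $P$ and $P'$ are distinct and non-adjacent. On average, a point of the cube lies on at least $|\Nn|/(q+1)$ planes of $\Nn$. Since $x$ is $\beta/2$-close to uniform and is sampled in proportion to this number, the probability that it lies on less than half the average is at most $\beta/2$. For the other points, each triple $(x,P,P')$ has probability at most $2(q+1)/(|\Nn|^2(q^2+q+1))$. At most $(q+1)\beta_0|\Nn|^2$ triples have $P,P'$ distinct and non-adjacent. The total probability is at most $\beta/2+4\beta_0$, which is $\beta$ for $\beta_0=\beta/8$.
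\end{proof}

\begin{lemma}\label{lm:cube}
For every $\delta>0$ there is $K$ such that the following holds. One can assign to some of the planes $P$ a form $g_P$ on the cube, with $g_P|_P=T(P)$, so that for all but $\delta E+K\theta q^6$ adjacent pairs $(P,P')$, the forms $g_P$ and $g_{P'}$ are defined and equal.
\end{lemma}
\begin{proof}
Call $P$ \emph{good} if $\Delta(P)\geq K_3q^2$ and $b(P)\leq\beta_0\Delta(P)^2$. The degrees of the other planes sum to at most $K_3q^2N+I(G)/\beta_0$. For good $P$, let $g_P$ be the form that Lemma~\ref{lm:dense} gives for the set of neighbors of $P$. It agrees with $T(P)$ on at least $0.9\Delta(P)/q>d$ lines, so $g_P|_P=T(P)$.

Call an adjacent pair $(P,P')$ \emph{loose} if $P'$ is non-adjacent to more than $\Delta(P)/10$ other neighbors of $P$. There are at most $10I(G)$ loose pairs. Suppose that $P,P'$ are good and adjacent, that neither order of the pair is loose, and that $\Delta(P)\geq\Delta(P')$. They have at least $0.9\Delta(P)-1$ common neighbors. On at least $0.7\Delta(P)-1>d$ of these, both $g_P$ and $g_{P'}$ agree with $T$. A nonzero form vanishes on at most $d$ planes, so $g_P=g_{P'}$.

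The number of exceptional pairs is $O(q^5+I(G))$, and Lemma~\ref{lm:transitive} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:proof}
We may assume that $\delta$ is small, and it suffices to find agreement $(1-O(\sqrt\delta))\eps$. We take $K$ large, so that in particular $1/q\leq\delta^3\eps$. Apply Lemma~\ref{lm:cube} in every cube $C$, and write $g_{P,C}$ for the form assigned to $P$ there.

Conditioned on $P\neq P'$, the test samples a uniform cube $C$, a uniform line $\ell\subseteq C$, and two distinct planes of $C$ through $\ell$. Call this distribution $\mathcal T$. Its acceptance probability is at most $\eps$. Averaging Lemma~\ref{lm:cube} over $C$ and using $\eps\geq K\theta$, we get
\[
\Pr_{\mathcal T}\big[\text{the test accepts, and $g_{P,C},g_{P',C}$ are not both defined and equal}\big]\leq2\delta\eps.
\]
Let $p_{C,g}$ be the fraction of planes $P\subseteq C$ with $g_{P,C}=g$, and let $p_{C,g}(\ell)$ be the same fraction among the planes of $C$ through $\ell$. Call $(\ell,P,C)$ \emph{typical} if $g=g_{P,C}$ is defined and $p_{C,g}(\ell)\leq2p_{C,g}$. By Lemma~\ref{lm:sample}, for every $C$,
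\[
\sum_g\E_\ell\big[p_{C,g}(\ell)^2\,\mathbf 1_{p_{C,g}(\ell)>2p_{C,g}}\big]\leq\sum_g\frac{4p_{C,g}}q\leq\frac4q.
\]
Therefore
\begin{equation}\label{eq:typical}
\Pr_{\mathcal T}\big[\text{the test accepts and $(\ell,P,C)$ is not typical}\big]\leq3\delta\eps.
\end{equation}

\paragraph{Anchors.}
An \emph{anchor} is a pair $a=(\ell,h)$ of a line and a form on it. Its \emph{class} is the set of planes $P\supseteq\ell$ with $T(P)|_\ell=h$. Let $w_a$ be the density of the class among the planes through $\ell$. Then $\eps=\E_\ell\sum_hw_a^2$. Let $\nu$ be the distribution on anchors proportional to $w_a^2$. Conditioned on acceptance, the test samples $a\sim\nu$ and two independent planes from its class. Call $a$ \emph{large} if $w_a\geq\delta\eps$. An anchor drawn from $\nu$ is large with probability at least $1-\delta$.

Let $\D_a$ be the distribution of $(P,C)$, where $P$ is uniform in the class of $a$ and $C\supseteq P$ is uniform. Let $\alpha_a$ be the probability under $\D_a$ that $(\ell,P,C)$ is not typical. Let $w_a(C)$ be the density of the class among the planes of $C$ through $\ell$. Under $\D_a$, the cube has density $w_a(C)/w_a$ with respect to a uniform cube through $\ell$. If $a$ is large, Lemma~\ref{lm:sample} shows that this density has variance at most $1/(qw_a)\leq\delta^2$. So $C$ is within distance $\delta$ of a uniform cube through $\ell$, and $w_a(C)\geq w_a/2$ except with probability $\delta$.

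Under $\mathcal T$, given $\ell$, the plane $P$ lies in the class of $a$ with probability $w_a$, and then $(P,C)\sim\D_a$. If moreover $a$ is large and $w_a(C)\geq w_a/2$, then $P'$ lies in the class with probability at least $w_a(C)-1/q\geq w_a/4$. Hence~\eqref{eq:typical} gives
\begin{equation}\label{eq:alpha}
\E_{a\sim\nu}\big[\alpha_a\mathbf 1_{a\text{ large}}\big]\leq13\delta.
\end{equation}

\paragraph{A plurality vote.}
Fix $a=(\ell,h)$ and a plane $Q\supseteq\ell$. Choose $C\supseteq Q$ uniformly, and then $P$ with $\ell\subseteq P\subseteq C$ uniformly. For a form $k$ on $Q$, let
\[
m_Q(k)=\frac1{w_a}\Pr\big[P\text{ is in the class of }a,\ (\ell,P,C)\text{ is typical, and }g_{P,C}|_Q=k\big].
\]
Let $k_Q$ maximize $m_Q$, and let $\gamma_a=\E_Q\sum_{k\neq k'}m_Q(k)m_Q(k')$. Define $f_a$ to be $k_Q$ on $Q\setminus\ell$ for every $Q\supseteq\ell$, and $h$ on $\ell$. For each $Q$ we have
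\[
\Big(\sum_{k\neq k_Q}m_Q(k)\Big)^2\leq\sum_{k\neq k'}m_Q(k)m_Q(k').
\]
A random point of $C$ outside $\ell$ determines a uniform plane $Q$ between $\ell$ and $C$. So, for $(P,C)\sim\D_a$ and a random point $x\in C$,
\begin{equation}\label{eq:vote}
\Pr\big[g_{P,C}\text{ is undefined or }g_{P,C}(x)\neq f_a(x)\big]\leq\alpha_a+\sqrt{\gamma_a}+1/q.
\end{equation}

To bound $\gamma_a$, sample $Q$ and two independent cubes $C,C'\supseteq Q$ first, and only then the line $\ell\subseteq Q$. If planes $P\subseteq C$ and $P'\subseteq C'$ through $\ell$ are in the same class, then $g_{P,C}$ and $g_{P',C'}$ agree on $\ell$. Two different forms on $Q$ agree on at most a $d/q^2$ fraction of its lines. By typicality,
\[
\E_\ell\sum_hw_a^2\gamma_a\leq\E_{Q,C,C'}\sum_{g|_Q\neq g'|_Q}4p_{C,g}\,p_{C',g'}\Pr_{\ell\subseteq Q}\big[g|_\ell=g'|_\ell\big]\leq\frac{4d}{q^2}\leq\delta^2\eps.
\]
Thus $\E_{a\sim\nu}\sqrt{\gamma_a}\leq\delta$. By~\eqref{eq:alpha} and Markov's inequality, with probability $1-O(\sqrt\delta)$ over $a\sim\nu$, the anchor is large and $\alpha_a+\sqrt{\gamma_a}\leq\sqrt\delta$.

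Fix such an anchor. A random line in a uniform cube through $\ell$ is skew to $\ell$ with probability $1-O(1/q)$, and is then uniform among the lines skew to $\ell$. These are a $1-O(1/q)$ fraction of all lines. So under $\D_a$, a random line of $C$ is within distance $\delta+O(1/q)$ of uniform. By~\eqref{eq:vote}, Lemma~\ref{lm:glue} applies with $\beta=2\sqrt\delta$ to the pair $(C,g_{P,C})$, where an undefined form is replaced by $0$. It gives a form $G_a$ on $V$ such that
\begin{equation}\label{eq:Ga}
\Pr_{\D_a}\big[g_{P,C}\text{ is defined and equals }G_a|_C\big]\geq1-O(\sqrt\delta).
\end{equation}

\paragraph{Global agreement.}
Call a pair $\ell\subseteq P$ \emph{good} if, for $a=(\ell,T(P)|_\ell)$, the form $G_a$ is defined and $G_a|_C=g_{P,C}$ for at least $0.9$ of the cubes $C\supseteq P$. In that case $G_a|_P=T(P)$. By~\eqref{eq:Ga} and Markov's inequality, conditioned on acceptance, both $(\ell,P)$ and $(\ell,P')$ are good with probability $1-O(\sqrt\delta)$.

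If $(\ell,P)$ and $(\ell',P)$ are both good, then their forms agree on at least $0.8$ of the cubes through $P$. They therefore agree on more than half of the points of $V$, and so they are equal. Thus each plane $P$ that belongs to a good pair has a well defined form $G_P$, and the sets $S_g=\{P:G_P=g\}$ are disjoint. Let $\mu_g$ be the measure of $S_g$.

The two planes of the test lie in a common $S_g$ with probability at least $(1-O(\sqrt\delta))\eps$, and they coincide with probability at most $1/q$. By Lemma~\ref{lm:expansion},
\[
(1-O(\sqrt\delta))\eps\leq\frac1q+\sum_g\Big(\mu_g^2+\frac{\mu_g}q\Big)\leq\frac2q+\max_g\mu_g.
\]
Since $g|_P=T(P)$ for every $P\in S_g$, the theorem follows.\qed

\subsection{Proof of Theorem~\ref{th:lower}}
We return to affine space. Write $q=r^2$, and let $d'$ be the largest power of $p$ that is at most $d$. Take an $\Ff_p$-subspace $W\subseteq\Ff_q$ of size $d'$, and let $\Lambda(z)=\prod_{w\in W}(z-w)$. This polynomial is additive.

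First let $n=3$. Call a plane \emph{vertical} if it contains a line parallel to the third axis, and assign $0$ to such planes. Every other plane $P$ has an equation $x_3=ax_1+bx_2+c$. Choose $\xi_P\in\Ff_q$ uniformly and independently, and set
\[
T(P)=\Lambda\big(a^rx_1+b^rx_2+\xi_P\big).
\]
Suppose that two distinct non-vertical planes $P,P'$ meet in a line with direction $(v_1,v_2,v_3)$. Then $(a-a',b-b')=\lambda(v_2,-v_1)$ for some $\lambda\neq0$. Along this line, $T(P)-T(P')$ is $\Lambda$ applied to an affine function with slope
\[
\lambda^r\big(v_2^rv_1-v_1^rv_2\big).
\]
The slope is zero exactly when $(v_1:v_2)\in\mathbb P^1(\Ff_r)$. If it is nonzero, the planes disagree. If it is zero, the affine function is a uniformly random constant, and the planes agree with probability $d'/q$.

With probability $1-O(1/q)$, the test picks two distinct non-vertical planes, and by symmetry $(v_1:v_2)$ is then uniform in $\mathbb P^1(\Ff_q)$. It lies in $\mathbb P^1(\Ff_r)$ with probability $(r+1)/(q+1)\geq1/r$. So for some choice of the $\xi_P$, the test picks distinct planes and accepts with probability at least $(1-O(1/q))\,d'/q^{3/2}$.

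Now fix any polynomial $g$. The non-vertical planes on which it agrees with $T$ agree with each other. So any two distinct pairs $(a,b)$ that occur among them differ by a vector whose direction lies in $\mathbb P^1(\Ff_r)$. Each line in the $(a,b)$-plane with a fixed direction outside $\mathbb P^1(\Ff_r)$ then contains at most one such pair, so there are at most $q$ pairs. This accounts for at most $q^2$ planes. There are $q^2+q$ vertical planes, so $g$ agrees with $T$ on at most a $3/q$ fraction of all planes.

For $n>3$, let $\pi\colon\Ff_q^n\to\Ff_q^3$ be the projection to the first three coordinates. Assign $T(\pi(P))\circ\pi$ to each plane $P$ on which $\pi$ is injective, and $0$ to the others. On at least a $1-2/q$ fraction of the affine cubes, $\pi$ is a bijection, and there the new table is a copy of the old one. Two distinct planes sampled by the test span a uniform affine cube, so the acceptance probability is still at least $(1-O(1/q))\,d'/q^{3/2}\geq d/(2p\,q^{3/2})$. A uniform plane is a uniform plane of a uniform affine cube, so every polynomial agrees with the table on at most a $3/q+2/q$ fraction of the planes.\qed

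\end{document}
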